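\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Sn}{\mathcal S_n}
\newcommand{\An}{\mathcal A_n}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\gap}{gap}
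\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\var}{Var}

\begin{document}

\title{Random Cayley graphs of the permutation group\\ are almost expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Cayley graph generated by two independent uniform permutations of $n$ points has spectral gap at least $(\log n)^{-50}$ with probability tending to one. Its mixing time and diameter are $O(n\log^3 n)$ in probability, which is optimal up to a factor $\log^2 n$. The earlier bounds, up to logarithms, were $n^{-3}$ for the gap, $n^3$ for the mixing time and $n^2$ for the diameter. The proof alters one generator by a transposition and runs the original and altered walks on the same letters. Their discrepancy is a conjugacy-invariant walk, whose rapid mixing shows that few alterations of a given pair can have a small gap.
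\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $\Sn$ be the group of permutations of $[n]=\{1,\dots,n\}$, and let $g=(x,y)$ be a pair of independent uniform elements of $\Sn$. By a theorem of Dixon~\cite{dixon}, the group $G$ which they generate is $\Sn$ or the alternating group $\An$ with high probability, that is, with probability tending to one as $n\to\infty$. Given $g$, consider the lazy random walk
\[
 Z_t=s_t\circ\dots\circ s_1,\qquad t=0,1,\dots,
\]
where the steps are independent, equal the identity with probability $1/2$, and equal each of $x,x^{-1},y,y^{-1}$ with probability $1/8$. Write $\mu$ for the uniform measure on $G$, and put
\[
 d_{TV}(t)=\max_{A\subset G}|\P(Z_t\in A\mid g)-\mu(A)|,\qquad \tmix(\delta)=\min\{t:d_{TV}(t)\le\delta\}.
\]
Let $\gap(g)$ be the difference between the two largest eigenvalues of the transition matrix of $Z$ on $G$, and let $\diam(g)$ be the diameter of the Cayley graph.

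It is a long-standing problem to decide whether these graphs are expanders, meaning that $\gap(g)$ stays bounded away from zero. Our main result is that they are, up to a power of $\log n$.

\begin{thm}\label{thm:gap}
With high probability, $\gap(g)\ge(\log n)^{-50}$.
\end{thm}

We have not tried to optimise the exponent. The same bound follows for every Schreier graph of $G$, for instance for the action on $k$-tuples, simultaneously for all $k$. It also follows that the walk mixes in time $n(\log n)^{O(1)}$. For this last question we obtain a better exponent directly.

\begin{thm}\label{thm:mix}
For each $\eps>0$ there is a constant $C$ with the following property. For each $\delta\in(0,1)$ and all sufficiently large $n$, with probability at least $1-\eps$,
\[
 \tfrac12 n\log n\le \tmix(\delta)\le Cn\log^3n\qquad\text{and}\qquad \tfrac12 n\log n\le\diam(g)\le Cn\log^3n .
\]
\end{thm}

The lower bounds come from counting words; the content is in the upper bounds. Our method does not remove the logarithms, and the following well-known conjecture is not proved here.

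\begin{conj}\label{conj}
There is $c>0$ such that $\gap(g)\ge c$ with high probability. In particular, the mixing time and the diameter are of order $n\log n$.
\end{conj}

\subsection{Relation to previous works on expansion}

Alon and Roichman~\cite{AR} showed that order $\log|G|$ random elements of any finite group give an expander. For $\Sn$ this requires order $n\log n$ generators. Kassabov~\cite{kassabov} constructed expanding generating sets of $\Sn$ of bounded size, but these are highly structured. In finite simple groups of Lie type of bounded rank, two random elements are known to suffice, by work of Bourgain and Gamburd~\cite{BG} and of Breuillard, Green, Guralnick and Tao~\cite{BGGT}. These proofs use a product theorem which has no direct analogue in $\Sn$.

For random permutations, expansion has been established in representations of low level. Friedman, Joux, Roichman, Stern and Tillich~\cite{FJRST} treated the action on $k$-tuples for fixed $k$. Strong convergence was proved by Bordenave and Collins~\cite{BC} for $k\le2$ and by Chen, Garza-Vargas, Tropp and van Handel~\cite{CGTV} for every fixed $k$. Cassidy~\cite{cassidy} reached $k$ as large as a small power of $n$. The Cayley graph is the case $k=n$. We use the last two results as our starting point.

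\subsection{Relation to previous works on mixing times}

Babai and Hayes~\cite{BH} proved the first polynomial bound on $\diam(g)$, using a method of Babai, Beals and Seress~\cite{BBS}. Schlage-Puchta~\cite{SP} improved it to $O(n^3\log n)$. Helfgott, Seress and Zuk~\cite{HSZ} obtained diameter $n^2(\log n)^{O(1)}$, mixing time $n^3(\log n)^{O(1)}$ and gap $n^{-3}(\log n)^{-O(1)}$. To our knowledge these powers of $n$ have not been improved since. With at least order $\log|G|$ random generators the picture is much more precise; see Zhu~\cite{zhu} for cutoff in that regime.

Walks whose steps are invariant under conjugation are far better understood. Diaconis and Shahshahani~\cite{DS} proved cutoff for random transpositions, and Berestycki and \c{S}eng\"ul~\cite{BS} proved it for all conjugacy classes of support $o(n)$. Olesker-Taylor, Teyssier and Th\'evenin~\cite{OTT} have since obtained sharp character bounds which cover larger classes. Our results show that this theory also controls a typical walk with two generators, although such a walk has no symmetry under conjugation.

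\paragraph{Comparison with \cite{HSZ} and \cite{BS}.}
The approach of \cite{BBS,BH,SP,HSZ} is to find a word in $x,y$ which evaluates to a cycle of bounded length, and to conjugate it by short words. In \cite{HSZ} that word has length about $n$, and it is used about $n$ times. We never look for such a word.

Instead we start from the path coupling viewpoint of \cite{BS}, in which one follows two walks differing by a transposition. We put the transposition $\tau$ into the \emph{generator}, replacing $x$ by $x\tau$, which does not change the law of $g$. When the same random word is read in both pairs, each occurrence of $x$ inserts a conjugate of $\tau$ into the discrepancy between the two products. If the occurrences which matter are far enough apart, this discrepancy is essentially the random transposition walk. With $J$ different alterations, the $J$ products therefore spread over about $(n!)^{J-1}$ points of $\Sn^J$. On the other hand, suppose that each altered pair has an almost invariant vector in an irreducible representation of dimension $d$. Then the joint walk has an eigenvalue close to one with multiplicity at least $d^J$. As in the multiplicity argument of Sarnak and Xue~\cite{SX}, this is impossible when $d^J$ is much larger than $n!$. So few alterations of any given pair are bad, and hence few pairs are bad.

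This handles representations of very large dimension. Tensor powers then give Theorem~\ref{thm:mix}. For Theorem~\ref{thm:gap} we run the same argument inside a moving subset of $[n]$, and use induction on the level of the representation.

\subsection{Organisation of the paper}

In Section~\ref{sec:spec} we state Theorem~\ref{thm:spec}, which bounds the gap in each irreducible representation, and deduce the main results from it. Section~\ref{sec:prelim} lists the results we quote and proves a trace inequality, Proposition~\ref{prop:trace}. Theorem~\ref{thm:spec} is proved in Section~\ref{sec:proof}. The main idea is easiest to see in Section~\ref{sec:large}, and the induction of Section~\ref{sec:induction} is not needed for Theorem~\ref{thm:mix}. Two appendices contain elementary facts about Young diagrams and about fixed points of words.

\section{Spectral bounds and mixing}\label{sec:spec}

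\subsection{Spectral theorem}

Let $[n]_k$ be the set of $k$-tuples of distinct points of $[n]$, and let $(n)_k$ be its cardinality. For a partition $\lambda$ of $n$, let $V_\lambda$ be the corresponding real irreducible representation, $d_\lambda$ its dimension and $\chi_\lambda$ its character. We write $\lambda_1$ and $\lambda_1'$ for the lengths of the first row and the first column, and call
\[
 \lev(\lambda)=n-\max(\lambda_1,\lambda_1')
\]
the \emph{level} of $\lambda$. Transposing the diagram tensors $V_\lambda$ with the sign representation. By Young's rule, $V_\lambda$ occurs in $\R^{[n]_k}$ if and only if it has a nonzero vector fixed by $\cS_{n-k}$, and this happens if and only if $\lambda_1\ge n-k$. Let $\Lambda_n$ be the set of partitions other than the trivial and the sign partitions.

For a vector $\psi$ in an orthogonal representation of $\Sn$, define its \emph{energy} by
\[
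 \cE_g(\psi)=\|x\psi-\psi\|^2+\|y\psi-\psi\|^2,
\]
and let $\gamma_\lambda=\gamma_\lambda(g)$ be the least energy of a unit vector in $V_\lambda$. The one-step operator $M$ of the lazy walk has spectrum in $[0,1]$, and $\langle\psi,(1-M)\psi\rangle=\cE_g(\psi)/8$. Hence its largest eigenvalue on $V_\lambda$ is $1-\gamma_\lambda/8$.

For a word $w$ of length $|w|$ in two letters $\sx,\sy$ and their inverses, we write $w(g)$ for its value at $g$. Letters are applied from right to left. The triangle inequality gives
\begin{equation}\label{eq:word}
 \|w(g)\psi-\psi\|\le|w|\sqrt{\cE_g(\psi)}.
\end{equation}

\begin{thm}\label{thm:spec}
\begin{enumerate}
\item[(i)] For each $\eps>0$ there is $c>0$ such that, for all large $n$, with probability at least $1-\eps$,
\[
 \gamma_\lambda\ge c\,\frac{\log d_\lambda}{n\log^3n}\qquad\text{for all }\lambda\in\Lambda_n.
\]
\item[(ii)] With high probability, $\gamma_\lambda\ge\frac12(\log n)^{-45}$ for all $\lambda\in\Lambda_n$ with $\lev(\lambda)\le n(\log n)^{-27}$.
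\end{enumerate}
\end{thm}

\subsection{Spectral bounds imply expansion and mixing}

We use the following estimate of Liebeck and Shalev~\cite[Theorem 1.1]{LS}:
\begin{equation}\label{eq:zeta}
 \sum_{\lambda\in\Lambda_n}d_\lambda^{-2}\to0\qquad\text{as }n\to\infty.
\end{equation}
If $\gamma_\lambda>0$ for all $\lambda\in\Lambda_n$, then $G$ is $\An$ when $x$ and $y$ are both even, and $\Sn$ otherwise. In the second case $M$ acts on the sign representation by a scalar in $[0,1/2]$.

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Work on the event in Theorem~\ref{thm:spec}(i), and let $t=\lceil 32c^{-1}n\log^3n\rceil$. Then $(1-\gamma_\lambda/8)^t\le d_\lambda^{-4}$ for $\lambda\in\Lambda_n$. By Fourier inversion and \eqref{eq:zeta},
\[
 n!\max_{\sigma\in\Sn}\big|\P(Z_t=\sigma\mid g)-\mu(\sigma)\big|\le2^{-t}+\sum_{\lambda\in\Lambda_n}d_\lambda^2(1-\gamma_\lambda/8)^t\to0.
\]
Thus $d_{TV}(t)\to0$, and every element of $G$ is reached by time $t$. For the lower bounds, at most $5^s$ elements can be reached by time $s$, and $5^s=o(n!)$ when $s\le\frac12n\log n$.
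\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Theorem~\ref{thm:spec}(i) implies that, with high probability, $\gamma_\lambda\ge\log d_\lambda/(n\log^4n)$ for all $\lambda\in\Lambda_n$. Suppose that $\lev(\lambda)>n(\log n)^{-27}$. We claim that $\log d_\lambda\ge\frac12n(\log n)^{-27}$. If $\max(\lambda_1,\lambda_1')\ge n/10$, this is Lemma~\ref{lem:dim}(a), applied to $\lambda$ or its transpose. Otherwise Lemma~\ref{lem:dim}(b) gives $d_\lambda\ge(5/e)^n$. Hence $\gamma_\lambda\ge\frac12(\log n)^{-31}$ for these $\lambda$. The remaining ones are covered by Theorem~\ref{thm:spec}(ii), so $\gap(g)\ge\frac1{16}(\log n)^{-45}$ with high probability.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Characters and random Schreier graphs}

By \cite[Theorem 1.1]{OTT}, if $\sigma\in\Sn$ has $f\ge1$ fixed points, then $|\chi_\lambda(\sigma)|/d_\lambda\le d_\lambda^{-(1/2-o(1))\log(n/f)/\log n}$, uniformly in $\sigma$ and $\lambda$. In particular, for large $n$ and any cycle $\sigma$ of length $r\in\{2,3\}$,
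\begin{equation}\label{eq:char}
 |\chi_\lambda(\sigma)|/d_\lambda\le d_\lambda^{-r/(3n\log n)}.
\end{equation}
Fourier inversion, \eqref{eq:zeta} and \eqref{eq:char} give the following form of the theorem of Diaconis and Shahshahani.

\begin{lemma}\label{lem:RT}
For all large $K$, a product of at least $6K\log K$ independent uniform transpositions in $\cS_K$ takes any given value with probability at most $3/K!$.
\end{lemma}

We need two results about the action of $g$ on tuples. The first is due to Cassidy~\cite{cassidy}. For $k\le n^{1/21}$, the second eigenvalue of $x+x^{-1}+y+y^{-1}$ on $\R^{[n]_k}$ is at most $2\sqrt3+o(1)$ with high probability. As $4-2\sqrt3>1/2$, the set
\begin{equation}\label{eq:G}
 \cG=\big\{g:\ \gamma_\lambda(g)\ge1/2\text{ whenever }n-n^{1/21}\le\lambda_1<n\big\}
\end{equation}
satisfies $\P(g\in\cG)\to1$.

The second is strong convergence in stable representations~\cite{CGTV}. Fix $k$ and an element of the group algebra of the free group on $\sx,\sy$. The norm of its value at $g$, acting on mean-zero functions on $[n]_k$, converges in probability to its norm in the regular representation of the free group. For fixed $R\ge1$, the words $\sy^R$ and $\sx\sy^R\sx^{-1}$ generate a free group of rank two, for which the norm of the adjacency operator is $2\sqrt3$. Consequently the set
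\begin{equation}\label{eq:GR}
 \cG_R=\big\{g:\text{ the lazy walk on $[n]_{16}$ driven by $(y^R,xy^Rx^{-1})$ has gap at least }1/16\big\}
\end{equation}
satisfies $\P(g\in\cG_R)\to1$.

A \emph{lazy word} of length $L$ in two given elements is a product of $L$ independent letters. Each letter is $1$ with probability $1/2$, and is otherwise uniform among the two elements and their inverses. The law of a lazy word is invariant under inversion. If the corresponding walk on $[n]_j$ has gap at least $1/16$ and $L\ge16(j+2)\log n$, then such a word $v$ satisfies
\begin{equation}\label{eq:unif}
 \big|(n)_j\,\P(vT=T')-1\big|\le n^je^{-L/16}\le n^{-2}\qquad\text{for all }T,T'\in[n]_j.
\end{equation}

\subsection{A trace inequality}

Fix integers $K\le n$, $q\ge0$ and $1\le J\le K/4$. A \emph{frame} is a set $S\subset[n]$ of size $K$, and an \emph{enumeration} of $S$ is a bijection $[K]\to S$. A \emph{state over $S$} is a family
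\[
 \xi=(X_i,Y_i)_{1\le i\le J},
\]
where each $X_i$ is an enumeration of $S$ and each $Y_i$ belongs to $[n]^q$. On a first reading one may take $K=n$ and $q=0$, so that the states are the elements of $\Sn^J$.

\begin{definition}
A \emph{move out of $S$} is a triple $(h,\sigma,T)$, where $h\in\Sn^J$, $\sigma\in\Sn$ and $T$ is a tuple of $2J$ distinct points of $S$, such that
\[
 h_i=\sigma\circ(T_{2i-1}\ T_{2i})\quad\text{on }S,\qquad 1\le i\le J.
\]
It sends a state $\xi$ over $S$ to the state $h\xi=(h_iX_i,h_iY_i)_i$ over $\sigma S$.

A symmetric operator $B$ on real functions of the states is \emph{admissible} if, for each frame $S$, there are real weights $b_S$ on the moves out of $S$ such that $B\delta_\xi=\sum b_S(h,\sigma,T)\,\delta_{h\xi}$ for all $\xi$ over $S$, and
\begin{equation}\label{eq:adm}
 \sum_{h,\sigma}|b_S(h,\sigma,T)|\le\frac{1+n^{-2}}{(K)_{2J}}\qquad\text{for every }T.
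\end{equation}
\end{definition}

Summing \eqref{eq:adm} over $T$ shows that $\|B\|\le1+n^{-2}$. The group $\cS_K^J$ acts on states by \emph{relabelling}, $X_i\mapsto X_i\pi_i^{-1}$. Since the weights depend on the state only through its frame, this action commutes with $B$.

\begin{prop}\label{prop:trace}
Let $K$ be sufficiently large and put $m=\lceil3K\log K\rceil$. Let $B$ be admissible, and let $\theta$ be an eigenvalue of $B$ on the isotypic component of type $V_{\nu^1}\otimes\dots\otimes V_{\nu^J}$ for the relabelling action. Then
\[
 \theta^{2m}\prod_{i=1}^Jd_{\nu^i}\le(n)_K\,(3n^q)^J\,K^{60J^2}.
\]
\end{prop}

\begin{proof}
The eigenvalue $\theta$ has multiplicity at least $\prod_id_{\nu^i}$, so the left hand side is at most $\operatorname{tr}B^{2m}$. We bound the total absolute weight of the sequences of $2m$ moves which start and end at a given state $\xi$.

Choose an auxiliary enumeration $X_0$ of the frame of $\xi$, and let a move $(h,\sigma,T)$ replace $X_0$ by $\sigma X_0$. Record at each move the tuple of labels $X_0^{-1}T\in[K]_{2J}$. The move multiplies $X_0^{-1}X_i\in\cS_K$ on the left by the transposition of the $(2i-1)$th and $2i$th recorded labels. Let $\Gamma_i$ be the product of these $2m$ transpositions. If the sequence returns to $\xi$ and $\tilde X_0$ is the final auxiliary enumeration, then $\Gamma_iX_0^{-1}X_i=\tilde X_0^{-1}X_i$ for each $i$. Thus
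\begin{equation}\label{eq:agree}
 \Gamma_1=\dots=\Gamma_J.
\end{equation}

By \eqref{eq:adm}, the sequences of moves with a prescribed record have total absolute weight at most $((1+n^{-2})/(K)_{2J})^{2m}$. By Lemma~\ref{lem:RT}, at most $(K(K-1))^{2mJ}(3/K!)^{J-1}$ records satisfy \eqref{eq:agree}. Moreover
\[
 \frac{(K(K-1))^J}{(K)_{2J}}\le(1-2J/K)^{-2J}\le e^{8J^2/K},
\]
and $2m\le7K\log K$. Therefore $|B^{2m}(\xi,\xi)|\le K^{60J^2}(3/K!)^{J-1}$. There are $\binom nK(K!\,n^q)^J$ states, and the result follows.
\end{proof}

\section{Proof of the spectral theorem}\label{sec:proof}

\subsection{Representations of large dimension}\label{sec:large}

\begin{prop}\label{prop:large}
For each $\eps>0$ there is $c>0$ such that, for all large $n$, with probability at least $1-\eps$ we have $\gamma_\lambda\ge c/\log n$ for every $\lambda$ with $d_\lambda\ge(n!)^{1/4}$.
\end{prop}

\begin{proof}
Fix a large integer $R_0$. Let $\eta=c/\log n$, where $c$ will depend only on $R_0$. Call a pair \emph{bad} if $\gamma_\lambda<\eta$ for some $\lambda$ with $d_\lambda\ge(n!)^{1/4}$.

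Suppose that $y$ has a cycle of length $R\in[R_0,R_0^2]$, and call its points $z_1,\dots,z_R$. For $i\le R/2$ put
\[
 \tau_i=(z_{2i-1}\ z_{2i}),\qquad g_i=(x\tau_i,y).
\]
Each $\tau_i$ commutes with $y^R$. Hence the words $\sy^R$ and $\sx\sy^R\sx^{-1}$ take the same values at $g$ and at every $g_i$. In particular, these pairs either all belong to $\cG_R$ or all fail to do so.

\medskip\noindent\textbf{Step 1.} We claim that if $g\in\cG_R$, then at most seven of the pairs $g_i$ are bad.

Suppose instead that $g_1,\dots,g_8$ are bad, after renumbering. For each $i\le8$, choose $\lambda^i$ with $d_{\lambda^i}\ge(n!)^{1/4}$ and a unit vector $\psi_i$ in the $\lambda^i$-isotypic component of $\R^{\Sn}$ with $\cE_{g_i}(\psi_i)<\eta$. Let a word $w$ act on $\R^{\Sn^8}$ through left multiplication by $(w(g_1),\dots,w(g_8))$, and put $\Psi=\psi_1\otimes\dots\otimes\psi_8$. Each of the letters $\sx,\sy$ moves $\Psi$ by at most $8\sqrt\eta$.

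Let $u,v$ be independent lazy words of length $L=\lceil288\log n\rceil$ in $\sy^R$ and $\sx\sy^R\sx^{-1}$. Let
\[
 W=u\,\sx^{\pm1}\,v,
\]
with an independent uniform sign, and let $B$ be the expectation of the action of $W$. This operator is symmetric, because $W^{-1}$ has the same law as $W$. The words $u,v$ have the same values at all the pairs, so we may regard them as permutations. We then have
\[
 u\,(x\tau_i)\,v=(uxv)\,(v^{-1}\tau_iv),\qquad u\,(x\tau_i)^{-1}v=(ux^{-1}v)\,(v^{-1}x\tau_ix^{-1}v).
\]
So each value of $W$ is a move with $K=n$, $q=0$ and $J=8$. Its tuple $T$ is $v^{-1}z$ or $v^{-1}xz$, where $z=(z_1,\dots,z_{16})$. By \eqref{eq:GR} and \eqref{eq:unif}, $B$ is admissible.

Let $M_0$ be the expected action of one letter of $u$. Its spectrum lies in $[0,1]$, so $1-M_0^L\le L(1-M_0)$. This gives
\[
 \E\|u\Psi-\Psi\|^2\le2L\langle\Psi,(1-M_0)\Psi\rangle\le32L(R+2)^2\eta,
\]
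and the same holds for $v$. It follows that
\[
 1-\langle\Psi,B\Psi\rangle=\tfrac12\E\|W\Psi-\Psi\|^2\le CR_0^4\,\eta\log n
\]
for an absolute constant $C$. Choose $c$ so that $\langle\Psi,B\Psi\rangle\ge e^{-1/100}$.

The isotypic decompositions of $\R^{\Sn}$ for left and right multiplication coincide. Hence $\Psi$ lies in the component of type $V_{\lambda^1}\otimes\dots\otimes V_{\lambda^8}$ for relabelling, and $B$ has an eigenvalue $\theta\ge e^{-1/100}$ there. Since $2m\le7n\log n$, Proposition~\ref{prop:trace} gives
\[
 e^{-0.07\,n\log n}(n!)^2\le n!\cdot3^8n^{3840}.
\]
This is false for large $n$, which proves the claim.

\medskip\noindent\textbf{Step 2.} Choose the cycle and the $\tau_i$ as functions of $y$. Given $y$, each $x\tau_i$ is uniform. Averaging the claim over $x$, we obtain
\[
 \P(g\text{ is bad},\ g\in\cG_R\mid y)\le\frac7{\lfloor R_0/2\rfloor}.
\]
The probability that $y$ has no cycle with length in $[R_0,R_0^2]$ tends to $\exp(-\sum_{R=R_0}^{R_0^2}1/R)\le1/R_0$. Also, $g$ belongs to all the sets $\cG_R$ with $R\le R_0^2$ with high probability. Taking $R_0$ large completes the proof.
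\end{proof}

\subsection{Tensor powers}

\begin{proof}[Proof of Theorem~\ref{thm:spec}(i)]
Assume that $g\in\cG$ and that the conclusion of Proposition~\ref{prop:large} holds with constant $c$. Let $\lambda\in\Lambda_n$, and let $\psi\in V_\lambda$ be a unit vector of energy $\eta=\gamma_\lambda$. Put
\[
 \beta=\frac{\log d_\lambda}{n\log n}\in(0,1/2],\qquad L=\lceil80\log n\rceil.
\]
We must show that $\eta$ is at least a constant times $\beta/\log^2n$. We may therefore assume that $4L\sqrt\eta\le\sqrt\beta$.

For a $3$-cycle $\sigma$, let $D(\sigma)=\|\sigma\psi-\psi\|$. By Schur's lemma and \eqref{eq:char}, the average of $D(\sigma)^2$ over all $3$-cycles is at least $2(1-e^{-\beta})\ge\beta$. By \eqref{eq:unif}, any two $3$-cycles are conjugate by the value of a word of length at most $L$. By \eqref{eq:word}, their values of $D$ thus differ by at most $2L\sqrt\eta$. It follows that $D(\sigma)\ge\sqrt\beta/2$ for \emph{every} $3$-cycle. Since $1+\sigma+\sigma^{-1}$ is positive semidefinite, we obtain
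\[
 -\tfrac12\le\langle\psi,\sigma\psi\rangle\le1-\beta/8 .
\]

Let $j=\lceil8\log n/\beta\rceil$ and $\Psi=\psi^{\otimes j}$. Then $|\langle\Psi,\sigma\Psi\rangle|\le1/n$ for every $3$-cycle $\sigma$. Decompose $\Psi=\sum_\nu\Psi_\nu$ into isotypic components for the diagonal action of $\Sn$. Let $c_2(\nu)$ be the sum of the squared contents of the boxes of $\nu$. There are fewer than $n^3/3$ cycles of length three, so Lemma~\ref{lem:content} gives
\[
 \sum_\nu\|\Psi_\nu\|^2c_2(\nu)\le\binom n2+\frac{n^2}3\le n^2.
\]
At least half of the mass of $\Psi$ is therefore carried by diagrams with $c_2(\nu)\le2n^2$. A first row or column of length $r$ contributes at least $(r-1)^3/3$ to $c_2(\nu)$. These diagrams thus have $\max(\nu_1,\nu_1')\le2n^{2/3}$, and Lemma~\ref{lem:dim}(b) gives $d_\nu\ge(n!)^{1/4}$ for large $n$. We conclude that $\cE_g(\Psi)\ge c/(2\log n)$.

On the other hand, $1-t^j\le j(1-t)$ for $t\in[-1,1]$, so
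\begin{equation}\label{eq:tensor}
 \cE_g(\psi^{\otimes j})\le j\,\cE_g(\psi).
\end{equation}
As $j\le9\log n/\beta$, this yields $\eta\ge c\beta/(18\log^2n)$.
\end{proof}

\subsection{Induction on the level}\label{sec:induction}

Throughout this section $n$ is large, $\ell=\log n$ and $\alpha=\ell^{-3}$. Write
\[
 \gamma^{(k)}(g)=\min\{\gamma_\lambda(g):\lambda\in\Lambda_n,\ \lev(\lambda)\le k\}.
\]
The following proposition is the inductive step. All implied constants are absolute.

\begin{prop}\label{prop:step}
Let $n^{1/50}\le k\le n\ell^{-27}$, $q=\lfloor k/(100\ell)\rfloor$ and $0<\eta\le\ell^{-45}$. Let $\cB$ be the set of pairs for which
\[
 \gamma^{(k)}\ge\eta\qquad\text{and}\qquad\gamma^{(k+q)}<(1-\alpha)\eta .
\]
If $\tau$ is a uniform transposition independent of $g$, then
\[
 \P\big(g\in\cG,\ (x\tau,y)\in\cB\big)=O(\ell^{-4}).
\]
\end{prop}

\paragraph{Discussion.}
We will apply Proposition~\ref{prop:trace} with frames of size $K=2k$. The choice of the frame costs a factor $n^K$, while each altered pair gains a factor exponential in $K$. We therefore need order $\log n$ altered pairs whose almost invariant vectors are all present on the same frame. The gap at level $k$ provides this, by forcing each vector to spread over a proportion of order $\alpha$ of all frames. It is enough for the new energy to be smaller than the old gap by a factor $1-\alpha$, and this is why the losses do not accumulate.

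We give the proof in four steps. Norms of functions on finite sets are taken with respect to the uniform probability measure, and $\E_S$ is the average over frames of size $K=2k$.

\medskip\noindent\textbf{Step 1.} We attach to each pair a unit vector over every frame.

Let $g'\in\cB$. There are $k'\in(k,k+q]$, $e\in\{0,1\}$ and $\lambda$ with $\lambda_1=n-k'$, such that $V_\lambda\otimes\sgn^e$ contains a unit vector $\psi$ with $\cE_{g'}(\psi)<(1-\alpha)\eta$. Realise $\psi$ as a function on $[n]_{k'}$. Since $V_\lambda$ does not occur in $\R^{[n]_{k'-1}}$, the sum of $\psi$ over any one coordinate, with the others fixed, is zero.

Extend $\psi$ by zero to $[n]_k\times[n]^{k'-k}$, add $k+q-k'$ coordinates on which it does not depend, and normalise. We can then regard it as a unit vector
\[
 \psi:[n]_k\to\cH,\qquad \cH=\R^{[n]^q}\otimes\sgn^e .
\]
It has the same energy as before, and its sum over each of its $k$ coordinates is still zero.

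The scalar function $f(X)=\|\psi(X)\|$ has $\E f^2=1$ and $\cE_{g'}(f)\le\cE_{g'}(\psi)$. As $\gamma^{(k)}(g')\ge\eta$, we get $\var f\le1-\alpha$, that is,
\begin{equation}\label{eq:flat}
 \E f\ge\sqrt\alpha.
\end{equation}

Define $F:[n]_K\to\cH$ by $F(X)=\psi(X_1,\dots,X_k)$. The group $\cS_K$ acts on such functions by permuting the $K$ coordinates, and this commutes with the action of $\Sn$. Write $F=\sum_\nu F_\nu$ for the isotypic decomposition under $\cS_K$, and let $F'$ be the sum of the terms with $\nu_1<7K/8$.

\begin{lemma}\label{lem:proj}
We have $\|F-F'\|^2\le2/k$, and every $\nu$ occurring in $F'$ satisfies $d_\nu\ge2^{K/9}$.
\end{lemma}

\begin{proof}
Each $F_\nu$ is invariant under permutations of the last $k$ coordinates. So only diagrams with $\nu_1\ge K/2$ occur, and the second assertion follows from Lemma~\ref{lem:dim}(a).

Consider the element
\[
 Q=\sum_{a\le k}\Big(1+\sum_{b>k}(a\ b)\Big)
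\]
of the group algebra of $\cS_K$. On vectors invariant under permutations of the last $k$ coordinates, each summand is $k+1$ times an orthogonal projection. Hence $\langle F_\nu,QF_\nu\rangle\ge0$ for all $\nu$. The zero sum property gives $\langle F,(a\ b)F\rangle\le0$ for $a\le k<b$, because $\sum_{s\ne s'}\langle v_s,v_{s'}\rangle=-\sum_s\|v_s\|^2$ whenever $\sum_sv_s=0$. Thus $\langle F,QF\rangle\le k$.

Suppose now that $\nu_1\ge7K/8$. The transpositions in $Q$ are all those of $\cS_K$ except $2\binom k2$ of them. By Lemma~\ref{lem:content},
\[
 \langle F_\nu,QF_\nu\rangle\ge\Big(\binom K2-\frac{K^2}8-2\binom k2\Big)\|F_\nu\|^2=\frac{k^2}2\|F_\nu\|^2.
\]
Summing over these $\nu$ gives the first assertion.
\end{proof}

For a frame $S$, let $\cF_S$ be the space of $\cH$-valued functions on the enumerations of $S$. Let $F_S,F'_S\in\cF_S$ be the restrictions of $F,F'$. Jensen's inequality and \eqref{eq:flat} give $\E_S\|F_S\|\ge\sqrt\alpha$. By Lemma~\ref{lem:proj} we then have $\E_S\|F'_S\|\ge\sqrt\alpha/2$. Define
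\[
 \Phi_S^{g'}=\frac{F'_S\oplus1}{\sqrt{1+\|F'_S\|^2}}\in\cF_S\oplus\R,\qquad a_S^{g'}=\frac{\|F'_S\|^2}{1+\|F'_S\|^2}.
\]
Thus $\Phi_S^{g'}$ is a unit vector, and $a_S^{g'}$ is the squared norm of its component in $\cF_S$. By the Cauchy--Schwarz inequality, $(\E_S\|F'_S\|)^2\le2\,\E_Sa_S^{g'}$. Hence
\begin{equation}\label{eq:active}
 \E_Sa_S^{g'}\ge\alpha/8\qquad\text{for }g'\in\cB.
\end{equation}
For $g'\notin\cB$ we put $e=0$, $\Phi^{g'}_S=0\oplus1$ and $a_S^{g'}=0$. All these choices are made as functions of $g'$ alone.

A permutation $\sigma$ maps $\cF_S\oplus\R$ isometrically onto $\cF_{\sigma S}\oplus\R$, acting trivially on $\R$. For $g'\in\cB$ we have $\cE_{g'}(F')\le\cE_{g'}(F)\le\eta$, and the map $v\mapsto v/\|v\|$ is $1$-Lipschitz on $\{\|v\|\ge1\}$. So \eqref{eq:word} gives, for every pair $g'$ and every word $w$,
\begin{equation}\label{eq:cov}
 \E_S\big\|w(g')\Phi^{g'}_S-\Phi^{g'}_{w(g')S}\big\|^2\le|w|^2\eta.
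\end{equation}

\medskip\noindent\textbf{Step 2.} We define the altered pairs and an operator which moves them together.

Let $N=\lceil\ell^8\rceil$ and $L=\lceil\ell^{10}\rceil$. Let $z$ be uniform in $[n]_{2N}$ and independent of $g$. For $i\le N$ put
\[
 \tau_i=(z_{2i-1}\ z_{2i}),\qquad g_i=(x\tau_i,y).
\]
Each $g_i$ is a uniform pair and is \emph{independent of $z$}. Write $\cF^i_S$, $\Phi^i_S$ and $a^i_S$ for the objects attached to $g_i$ in Step 1. The vectors
\[
 \Psi_S=\bigotimes_{i=1}^N\Phi^i_S\in\bigotimes_{i=1}^N(\cF^i_S\oplus\R)
\]
form a unit vector $\Psi$ in the direct sum of these spaces over $S$, with squared norm $\E_S\|\cdot\|^2$.

Let $u,v$ be independent lazy words of length $L$ in $\sx,\sy$. Consider the string of $4L+1$ letters
\[
 w=w''\,\sx\,w',\qquad w'=\sy^Lv,\qquad w''=u\,\sy^L.
\]
Let $S$ be an independent uniform frame, and move it by the letters of $w$ evaluated at $g$. Say that there is a \emph{hit} if all points of $z$ lie in $w'(g)S$. Given $g$, $z$ and $w$, this has probability $p=(K)_{2N}/(n)_{2N}$.

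Say that the hit is \emph{clean} if the moving frame contains no point of $z$ just before any other occurrence of $\sx$, or just after any occurrence of $\sx^{-1}$. Let $\cC$ be the event that there is a clean hit. On $\cC$, the alteration is felt by the frame only at the middle letter. Hence, for every $i$,
\begin{equation}\label{eq:clean}
 w'(g_i)=w'(g)\quad\text{and}\quad w(g_i)=w''(g)\,x\,\tau_i\,w'(g)\qquad\text{on }S .
\end{equation}
In particular $w(g_i)S=w(g)S$, since $\tau_i$ preserves $w'(g)S$. So $w_*=\bigotimes_iw(g_i)$ maps the space over $S$ to the space over $w(g)S$.

Given $g$ and $z$, let $B$ be the symmetric operator with quadratic form
\[
 \langle\Theta,B\Theta\rangle=p^{-1}\,\E_{S,w}\big[\1_\cC\,\langle w_*\Theta_S,\Theta_{w(g)S}\rangle\big].
\]
Since every $\Psi_S$ is a unit vector,
\begin{equation}\label{eq:UD}
 1-\langle\Psi,B\Psi\rangle=\cU+\tfrac12\cD,
\end{equation}
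where
\[
 \cU=p^{-1}\,\P_{S,w}(\text{there is a hit which is not clean}),\qquad \cD=p^{-1}\,\E_{S,w}\big[\1_\cC\,\|w_*\Psi_S-\Psi_{w(g)S}\|^2\big].
\]

\medskip\noindent\textbf{Step 3.} We show that $\Psi$ is almost invariant under $B$, on average over $g$ and $z$.

\begin{lemma}\label{lem:errors}
We have $\E\,\cD=O(\ell^{-9})$ and $\E\,\cU=O(\ell^{-9})$.
\end{lemma}

\begin{proof}
The distance between two tensor products of unit vectors is at most the sum of the distances between the factors. Together with \eqref{eq:clean}, this gives
\[
 \E\,\cD\le N\sum_{i=1}^Np^{-1}\,\E\Big[\1_{\{z\subset w'(g_i)S\}}\,\big\|w(g_i)\Phi^i_S-\Phi^i_{w(g_i)S}\big\|^2\Big].
\]
The squared norm in the $i$th term is a function of $(g_i,S,w)$, and this triple is independent of $z$. Averaging over $z$ first replaces the indicator by $p$. By \eqref{eq:cov}, $\E\,\cD\le N^2(4L+1)^2\eta=O(\ell^{-9})$.

Next, $\E\,\cU$ is the conditional probability that a hit is not clean. Conditionally on a hit, $(g,S,w)$ keeps its law, and each $z_j$ has the form $w'(g)s$ with $s$ uniform in $S$. Fix $w$ and one of the at most $2L$ other occurrences of $\sx^{\pm1}$. Let $\tilde w$ be the product of the letters applied up to the moment at which cleanliness is tested for this occurrence. The point $z_j$ violates the test precisely when $r(g)s\in S$, where $r=\tilde w^{-1}w'$.

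The word $r$ is conjugate to $\sy^Lv_1$ or to $(u_1\sy^L\sx)^{-1}$, where $v_1$ and $u_1$ are segments of $v$ and $u$ respectively. The relevant word $v$ or $u$ contains a letter $\sx^{\pm1}$, so it has fewer than $L$ letters $\sy^{-1}$. The exponent sum of $\sy$ in $r$ is therefore nonzero. Thus $r$ is conjugate to a nontrivial word of length at most $2L+1$.

The point $s$ is uniform in $[n]$, and given $s$ the rest of $S$ is uniform. By Lemma~\ref{lem:fix},
\[
 \P(r(g)s\in S)\le\frac Kn+\frac{2(2L+1)^2}n=O(\ell^{-27}).
\]
A union bound over the $2N$ points and the $2L$ occurrences gives $\E\,\cU=O(\ell^{-9})$.
\end{proof}

\medskip\noindent\textbf{Step 4.} We show that $B$ contracts when many altered pairs are present.

Expand $\bigotimes_i(\cF^i_S\oplus\R)$ according to the set $I\subset[N]$ of factors in which $\cF^i_S$ is chosen. This gives orthogonal decompositions $\Psi=\bigoplus_I\Psi_I$ and $B=\bigoplus_IB_I$. The operator $B_I$ acts on functions of the states of Section~\ref{sec:prelim}, with $J=|I|$.

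\begin{lemma}\label{lem:contract}
Suppose that $g\in\cG$. Then $\|B_I\|\le1+n^{-2}$ for all $I$. If $|I|\ge100\ell$, then $\langle\Psi_I,B_I\Psi_I\rangle\le\frac12\|\Psi_I\|^2$.
\end{lemma}

\begin{proof}
The operator $B_I$ is the average of a forward operator and its adjoint. By \eqref{eq:clean}, the forward operator is a sum of moves
\[
 h_i=w(g_i),\qquad\sigma=w(g),\qquad T=w'(g)^{-1}z=v(g)^{-1}y^{-L}z,
\]
where we keep only the entries of $h$ and $T$ belonging to $I$. The adjoint is a sum of moves
\[
 h_i=w(g_i)^{-1},\qquad\sigma=w(g)^{-1},\qquad T=w''(g)xz=u(g)y^Lxz.
\]
In both cases the word $w$ has weight $p^{-1}\P(w)$ if the corresponding hit is clean, and zero otherwise. The weight is multiplied by a sign coming from the spaces $\cH$, which depends only on $w$.

As $g\in\cG$ and $L\ge16(2N+2)\ell$, we may apply \eqref{eq:unif} to $2N$-tuples. In each direction, any given $2N$-tuple of points of the starting frame receives total absolute weight at most
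\[
 \frac{1+n^{-2}}{p\,(n)_{2N}}=\frac{1+n^{-2}}{(K)_{2N}}.
\]
Summing over all tuples gives the bound on $\|B_I\|$, including when $I$ is empty. Summing only over the entries which do not belong to $I$ shows that $B_I$ is admissible when $I$ is nonempty.

Over each frame, $\Psi_I$ is a scalar multiple of the tensor product of the vectors $F'_S$ attached to the pairs $g_i$, $i\in I$. By Lemma~\ref{lem:proj}, it therefore lies in isotypic components with $d_{\nu^i}\ge2^{K/9}$ for every $i\in I$. Let $\theta$ be an eigenvalue of $B_I$ on such a component, and suppose that $J=|I|\ge100\ell$. We have $q\ell\le K/200$ and $J\log K\le N\ell=o(K)$. Proposition~\ref{prop:trace} now gives
\[
 \theta^{2m}\le n^K(3n^q)^JK^{60J^2}2^{-JK/9}\le e^{K\ell-0.07JK}\le e^{-6K\ell}.
\]
Since $2m\le7K\ell$, we conclude that $|\theta|\le e^{-6/7}<1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
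Let $H=\sum_{|I|\ge100\ell}\|\Psi_I\|^2$. On the event $\{g\in\cG\}$, Lemma~\ref{lem:contract} and \eqref{eq:UD} give
\[
 H\le2\,\cU+\cD+2n^{-2}.
\]
On the other hand,
\[
 \|\Psi_I\|^2=\E_S\prod_{i\in I}a^i_S\prod_{i\notin I}(1-a_S^i).
\]
These numbers form a probability distribution on subsets of $[N]$. By \eqref{eq:active},
\[
 \frac\alpha8\,\#\{i:g_i\in\cB\}\le\sum_i\E_Sa_S^i=\sum_I|I|\,\|\Psi_I\|^2\le100\ell+NH.
\]
Multiply by $\1_{\{g\in\cG\}}/N$ and take expectations. Each $\tau_i$ is a uniform transposition independent of $g$, so Lemma~\ref{lem:errors} yields
\[
 \frac\alpha8\,\P\big(g\in\cG,\ (x\tau,y)\in\cB\big)\le\frac{100\ell}N+O(\ell^{-9})=O(\ell^{-7}).
\]
As $\alpha=\ell^{-3}$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spec}(ii)]
Let $k_0=\lceil n^{1/50}\rceil$. We first check that $\gamma^{(k_0)}\ge1/8$ for every pair in $\cG$. Let $\lambda\in\Lambda_n$ have level at most $k_0$, and let $\psi\in V_\lambda$ be a unit vector. The representation $V_\lambda\otimes V_\lambda$ is unchanged when $\lambda$ is transposed, so it embeds in $\R^{[n]_{k_0}\times[n]_{k_0}}$. All its constituents thus have first row of length at least $n-2k_0$. The projection of $\psi\otimes\psi$ onto the invariant vectors has squared norm $1/d_\lambda\le1/2$. By \eqref{eq:G} its energy is at least $1/4$, and by \eqref{eq:tensor} the energy of $\psi$ is at least $1/8$.

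Now define
\[
 k_{s+1}=k_s+\lfloor k_s/(100\ell)\rfloor,\qquad\eta_s=(1-\alpha)^s\ell^{-45},
\]
and let $s_*$ be the first index with $k_{s_*}>n\ell^{-27}$. Then $s_*=O(\ell^2)$, so $\eta_{s_*}\ge\frac12\ell^{-45}$ for large $n$. For $s<s_*$, let $\cB_s$ be the set in Proposition~\ref{prop:step} with parameters $k_s$ and $\eta_s$. A pair in $\cG$ with $\gamma^{(k_{s_*})}<\eta_{s_*}$ belongs to some $\cB_s$, as one sees by considering the first index at which the inequality $\gamma^{(k_s)}\ge\eta_s$ fails.

Finally, $g'=(x\tau,y)$ has the same law as $g$. Therefore
\[
 \P\big(\gamma^{(k_{s_*})}(g')<\eta_{s_*}\big)\le2\,\P(g\notin\cG)+\sum_{s<s_*}\P(g\in\cG,\ g'\in\cB_s)\le2\,\P(g\notin\cG)+O(\ell^{-2}),
\]
which tends to zero.
\end{proof}

\appendix

\section{Young diagrams}

The facts in this appendix are standard. The content of a box is its column number minus its row number.

\begin{lemma}\label{lem:dim}
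Let $\lambda$ be a partition of $n$.
\begin{enumerate}
\item[(a)] If $1\le j\le\min(\lambda_1,n-\lambda_1)$, then $d_\lambda\ge2^{j-1}$.
\item[(b)] We have $d_\lambda\ge n!\,/\,(2\max(\lambda_1,\lambda_1'))^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that $d_\lambda$ counts standard tableaux. For (a), fix a standard ordering of the boxes below the first row. Take a sequence of $j$ symbols $A$ and $j$ symbols $B$ in which the $i$th $A$ precedes the $i$th $B$ for every $i$. Write the positions of the $A$'s at the start of the first row, and the positions of the $B$'s in the first $j$ lower boxes. The $i$th lower box lies in one of the first $i$ columns, so this is a standard tableau of a subdiagram of $\lambda$. It extends to a standard tableau of $\lambda$. The number of such sequences is the $j$th Catalan number, which is at least $2^{j-1}$. Part (b) follows from the hook length formula.
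\end{proof}

\begin{lemma}\label{lem:content}
Let $\nu$ be a partition of $K$. The sum of all transpositions in $\cS_K$ acts on $V_\nu$ by a scalar which is at least $\binom K2-K(K-\nu_1)$. The sum of all $3$-cycles acts by the scalar $c_2(\nu)-\binom K2$, where $c_2(\nu)$ is the sum of the squared contents.
\end{lemma}

\begin{proof}
Symmetric polynomials in the Jucys--Murphy elements $\sum_{a<b}(a\ b)$, $1\le b\le K$, act on $V_\nu$ by their values at the contents of $\nu$. The sum of these elements is the sum of all transpositions. The sum of their squares is $\binom K2$ plus the sum of all $3$-cycles. It remains to bound the sum of the contents. Put $j=K-\nu_1$. In a standard ordering, the $i$th box below the first row has content at least $-i$. The sum is therefore at least $\binom{K-j}2-\binom{j+1}2=\binom K2-jK$.
\end{proof}

\section{Fixed points of words}

\begin{lemma}\label{lem:fix}
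Let $r$ be a nontrivial reduced word of length $t\le n/2$, and let $s\in[n]$. Then $\P(r(g)s=s)\le2t^2/n$.
\end{lemma}

\begin{proof}
Follow $s$ through the letters of $r$, revealing values of $x$ and $y$ as they are needed. Suppose that the points visited so far are distinct. Since $r$ is reduced, the next value has not yet been revealed. It is uniform on a set of at least $n-t$ points, of which at most $t$ have been visited. The probability that the trajectory ever repeats a point is thus at most $t^2/(n-t)$.
\end{proof}

\end{document}
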